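\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainresult}{Theorem}
\renewcommand{\themainresult}{\Alph{mainresult}}
\newtheorem{maincorollary}[mainresult]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Pj}{\mathbb P}
\newcommand{\NA}{\mathrm{NA}}
\newcommand{\Fna}{\mathcal F^{\NA}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Aut}{Aut}

\title[Scalar-flat K\"ahler surfaces]{The Yau--Tian--Donaldson conjecture for scalar-flat K\"ahler surfaces}
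\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a polarized smooth projective surface with $K_X\cdot L=0$ carries a scalar-flat K\"ahler metric in $c_1(L)$ if and only if it is K-polystable. Thus the original, non-uniform Yau--Tian--Donaldson conjecture, which is false in general, holds for all surfaces of zero total scalar curvature. When $K_X\cdot L<0$, the same proof shows that test configurations decide, with no uniformity assumption, whether $c_1(L)$ contains a metric of positive scalar curvature. The main point is arithmetic. A borderline destabilizer can be replaced by a piecewise affine family of divisors supported on a tree. Its equilibrium equations are solved by successive real square roots, and a definiteness argument shows that these roots are rational.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact K\"ahler surface and $\alpha$ a K\"ahler class. The total scalar curvature of every metric in $\alpha$ has the sign of $c_1(X)\cdot\alpha$. When this number is positive, one may ask for a metric of positive scalar curvature (PSC) in $\alpha$. When it vanishes, one may ask for a scalar-flat metric, that is, an anti-self-dual K\"ahler metric. Apart from the Ricci-flat case, both questions concern rational and ruled surfaces \cite{Yau74}.

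Every such surface has a PSC K\"ahler metric in some class \cite{Bro26}. Scalar-flat metrics have been constructed on many of them, using circle actions, deformations and gluing \cite{LeB91,LS93,KLP97,RS05}. In a prescribed class, however, the sign of $c_1(X)\cdot\alpha$ is not sufficient. On minimal ruled surfaces the complete answer is given in \cite{BdB88,AT06} for scalar-flat metrics and by Sha \cite{Sha26c} for PSC metrics. In both cases the obstruction is a test configuration. We show that this is so on every polarized surface.

The Yau--Tian--Donaldson conjecture \cite{Don02} predicts that $c_1(L)$ contains a K\"ahler metric of constant scalar curvature (cscK) if and only if $(X,L)$ is \emph{K-polystable}. This means that every normal ample test configuration has nonnegative Donaldson--Futaki invariant, with equality only for products. The conjecture holds for anticanonically polarized Fano manifolds \cite{CDS15,Tia15} and for toric surfaces \cite{Don09}. In general, existence is equivalent to stronger, completed or uniform, stability conditions \cite{BJ25,DZ25,Tru26}. The original statement was disproved by Liu \cite{Liu26}, with a fivefold which, following \cite{ACGT08}, is destabilized only by an irrational degeneration. Our first result shows that this cannot happen for scalar-flat surfaces.

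\begin{mainresult}\label{thm:A}
Let $X$ be a smooth projective surface and $L$ an ample line bundle with $K_X\cdot L=0$. Then $c_1(L)$ contains a scalar-flat K\"ahler metric if and only if $(X,L)$ is K-polystable.
\end{mainresult}

There is no assumption on the automorphism group, on the position of the blown-up points, or on the sizes of the exceptional curves. The necessity of K-polystability is known \cite{BDL20}; the converse is new.

For the PSC problem, put $\overline S=-2K_X\cdot L/L^2$ and
\[
\Fna=M^{\NA}+\overline S\,J^{\NA}.
\]
Sha \cite{Sha26a,Sha26b} proved that, when $\overline S>0$, a PSC metric exists if and only if $\Fna\ge\delta J^{\NA}$ on test configurations for some $\delta>0$. On surfaces the constant $\delta$ can be dropped.

\begin{mainresult}\label{thm:B}
Let $X$ be a smooth projective surface and $L$ an ample line bundle with $K_X\cdot L<0$. Then $c_1(L)$ contains a PSC K\"ahler metric if and only if $\Fna>0$ for every nontrivial normal ample test configuration.
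\end{mainresult}

Both conditions can be read on surfaces. A \emph{model} is a smooth projective surface $Y$ with a birational morphism to $X$; we omit pullbacks from the notation. A \emph{polygonal family} on $Y$ is a nonzero family of effective $\R$-divisors $D_\tau=\sum_Ed_E(\tau)E$, $\tau\le0$, with the following properties:
\begin{itemize}
\item $\Delta=\Supp D_0$ has simple normal crossings (snc);
\item each $d_E$ is convex, is piecewise affine with finitely many pieces, and vanishes for $\tau\ll0$;
\item $P_\tau=L-D_\tau$ is nef.
\end{itemize}
It is \emph{rational} if all the affine pieces have rational coefficients. We write $\Delta_\tau=\Supp D_\tau$.

\begin{maincorollary}\label{cor:C}
Suppose that $K_X\cdot L<0$, or that $K_X\cdot L=0$ and $X$ has no nontrivial $\C^*$-action. Then $c_1(L)$ contains a PSC, respectively scalar-flat, K\"ahler metric if and only if
\begin{equation}\label{eq:criterion}
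\int_{-\infty}^0\bigl(L\cdot\Delta_\tau-(K_Y+\Delta_\tau)\cdot D_\tau\bigr)\,d\tau>0
\end{equation}
for every rational polygonal family for which the dual graph of $\Delta$ is a tree.
\end{maincorollary}

For example, let $C$ be the Harder--Narasimhan section of an unstable ruled surface with fibre $F$. For $D_\tau=(L\cdot F+\tau)_+C$, condition \eqref{eq:criterion} is the inequality of \cite[Theorem~A]{Sha26c}.

The analytic input of the paper is taken from \cite{BJ25,Sha26b,Tru26}. It gives a finite-energy potential on which $\Fna$ vanishes, and our task is to turn this potential into a test configuration. The model for this is Donaldson's reduction to simple piecewise linear functions on toric surfaces \cite{Don02}. Here there is no torus action, and the destabilizer may have many pieces, whose relative speeds are a priori irrational. Our families of divisors are test curves in the sense of \cite{RWN14}. Lemma~\ref{lem:formula} is a variant of formulas in \cite{RT06,DL23,Xia23}, and we derive it from \cite{Li23}. The new ingredients are the reduction to a tree, the conserved fluxes along its edges, and the proof that they are rational. The argument uses that the integrand of \eqref{eq:criterion} is affine in $D_\tau$, and we make no claim about cscK metrics of nonzero scalar curvature.

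\subsection*{Organization of the paper}
Section~\ref{sec:prelim} states the results that we use and expresses $\Fna$ through Zariski decompositions. Section~\ref{sec:polygonal} replaces a zero of $\Fna$ by a polygonal family. Section~\ref{sec:equilibrium} derives its equilibrium equations, and Section~\ref{sec:galois} proves that its fluxes are rational. Section~\ref{sec:proofs} constructs the test configuration and proves the main results.

\section{Preliminaries}\label{sec:prelim}

Throughout, $K_X\cdot L\le0$ and $V=L^2$. Note that $\Fna=M^{\NA}$ when $K_X\cdot L=0$.

\subsection{Non-Archimedean potentials}

Normal ample test configurations define a set $\mathcal H$ of potentials inside the finite-energy space $\mathcal E^1$; see \cite{BHJ2017,BJ22}. A potential $\varphi$ is determined by its values on divisorial valuations, and $\sup\varphi$ is its value at the trivial valuation. For a prime divisor $E$ over $X$, the function $s\mapsto\varphi(s\ord_E)$ is convex, nonincreasing and Lipschitz, with a Lipschitz constant depending only on $E$. We write $A(E)$ for the log discrepancy of $E$. We use the following results.

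\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} \cite[Theorem~B]{BJ25} Let $T$ be a maximal compact torus of automorphisms of $(X,L)$ on which the Futaki character vanishes. A cscK metric exists if and only if $M^{\NA}\ge0$ on $T$-invariant potentials in $\mathcal E^1$, with equality only for the real product configurations induced by $\operatorname{Lie}T$, up to constants.
\item\label{R2} \cite{Sha26b} If $\overline S>0$, a PSC metric exists if and only if $\Fna(\varphi)>0$ for every nonconstant $\varphi\in\mathcal E^1$.
\item\label{R3} \cite[Corollary~A]{Tru26} Every $\varphi\in\mathcal E^1$ of finite entropy is a strong limit of potentials $\varphi_j\in\mathcal H$ with convergent entropies. In particular $\Fna(\varphi_j)\to\Fna(\varphi)$.
\item\label{R4} \cite{Li23} Let $\mathcal X$ be a smooth test configuration dominating $X\times\Pj^1$, and let $\mathcal L$ be the sum of $L$ and a $\Q$-divisor supported on $\mathcal X_0$. If the psh envelope $\varphi$ of $\mathcal L$ has $\sup\varphi=0$, then for $c\gg0$
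\[
V\Fna(\varphi)=K^{\log}_{\mathcal X/\Pj^1}\cdot\langle(\mathcal L+c\mathcal X_0)^2\rangle-2cK_X\cdot L .
\]
\item\label{R5} \cite[Section~7]{BHJ2017} A normalized base change multiplies $M^{\NA}$ by its degree. After a suitable one, $M^{\NA}$ equals the Donaldson--Futaki invariant.
\end{enumerate}

From now until the proof of Corollary~\ref{cor:C} we assume that
\begin{equation}\label{eq:S}
\Fna\ge0\ \text{ on }\mathcal H,\quad\text{and hence on }\mathcal E^1\text{ by \ref{R3}}.
\end{equation}

\subsection{Paths of divisors}

Let $x=\sum x_EE$ be an effective $\R$-divisor on a model $Y$, with $L-x$ big. Let $P(x)$ be the positive part of the Zariski decomposition of $L-x$, and write $P(x)=L-D(x)$. We call $D(x)$ the \emph{hull} of $x$. It is the smallest divisor $D\ge x$ with $L-D$ nef, so it is nondecreasing and convex in $x$. It is also locally piecewise affine over $\Q$ \cite{BKS04}. Define
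\begin{equation}\label{eq:Phi}
\Phi(x)=(K_Y+\Supp x)\cdot P(x)-K_X\cdot L=\sum_{x_E>0}A(E)\,P(x)\cdot E-K_X\cdot D(x).
\end{equation}
The two expressions agree because an exceptional curve outside $\Supp x$ is orthogonal to $P(x)$. We may add any curves orthogonal to $P(x)$ to $\Supp x$. Thus $\Phi(x)=\Phi(D(x))$, and $\Phi$ is unchanged by pullback to a higher model. The second expression shows that, on a fixed model,
\begin{equation}\label{eq:small}
\Phi(D)>0\quad\text{if $D\neq0$ is small and $L-D$ is nef.}
\end{equation}
Indeed, if $D$ has a non-exceptional component $E$, then $\Phi(D)\ge L\cdot E-O(|D|)$. Otherwise $K_X\cdot D=0$ and $P\cdot D=-D^2>0$.

A \emph{path} is a family $x(\tau)$, $\tau<\tau_0$, supported on finitely many curves, with convex, nonnegative, integrable coefficients and with $L-x(\tau)$ big. Its \emph{cost} is $\int^{\tau_0}\Phi(x(\tau))\,d\tau$. We usually translate so that $\tau_0=0$.

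A \emph{family} is a nonzero path $D_\tau$ with snc support and $P_\tau=L-D_\tau$ nef, extended continuously to $\tau=0$. We write $h(\tau)=\Phi(D_\tau)$, which is the integrand of \eqref{eq:criterion}. A polygonal family is a family, since by convexity $P_\tau$ is big for $\tau<0$.

Suppose that each $x_E$ is the maximum of $0$ and finitely many functions $\lambda(\tau-c)$, with $\lambda>0$ and $c$ rational. Let $\varphi_x$ be the largest potential $\varphi\le0$ with $\varphi(\lambda^{-1}\ord_E)\le c$ for all these data. It corresponds to the filtration
\begin{equation}\label{eq:filtration}
H^0\bigl(Y,kL-\lceil kx(j/k)\rceil\bigr)\subset H^0(X,kL),\qquad j\le0,
\end{equation}
so that $\varphi_x(v)=\sup_{\tau<0}\{\tau-v(D(x(\tau)))\}$. Every $\varphi\in\mathcal H$ with $\sup\varphi=0$ has this form, because its filtration is defined by its Rees valuations \cite[Section~5]{BHJ2017}.

\begin{lemma}\label{lem:formula}
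For such a path, $V\Fna(\varphi_x)=2\int_{-\infty}^0\Phi(x(\tau))\,d\tau$. If $\varphi_x\in\mathcal H$, then also
\begin{equation}\label{eq:IJ}
V(3J^{\NA}-I^{\NA})(\varphi_x)=2\int_{-\infty}^0L\cdot D(x(\tau))\,d\tau .
\end{equation}
\end{lemma}

\begin{proof}
Choose $\mathcal X$ as in \ref{R4} whose central components induce all the valuations $\lambda^{-1}\ord_E$. Choose $\mathcal L$ so that its model function equals $c$ at these valuations, $0$ at the trivial valuation, and $1$ at the other components. Its envelope is $\varphi_x$.

Adding $tK^{\log}_{\mathcal X/\Pj^1}$ to $\mathcal L$ replaces $L$ by $L+tK_X$ and adds $tA(v)$ to the value at $v$. Decomposing sections into weight spaces gives, for $c\gg0$ and small $t$,
\[
\vol\bigl(\mathcal L+c\mathcal X_0+tK^{\log}_{\mathcal X/\Pj^1}\bigr)=3\int_{-c}^0\vol\bigl(L+tK_X-x^t(\tau)\bigr)\,d\tau,
\]
where $x^t$ is obtained by replacing each $\lambda(\tau-c)$ by $\lambda(\tau-c)-tA(E)$. Differentiate at $t=0$ using \cite{BFJ09}, and apply \ref{R4} and \eqref{eq:Phi}. Differentiating in the direction $L$ instead gives \eqref{eq:IJ}, since $L\cdot\mathcal L^2=-V(3J^{\NA}-I^{\NA})$ for a nef representative $\mathcal L$ of $\varphi_x$.
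\end{proof}

\begin{lemma}\label{lem:nonneg}
Every path has nonnegative cost.
\end{lemma}

\begin{proof}
Approximate $x$ from below by an increasing sequence of paths as in Lemma~\ref{lem:formula}. Their costs are nonnegative by \eqref{eq:S}, and the integrands converge pointwise. They are uniformly bounded on bounded intervals. Near $-\infty$ they are $O(|x(\tau)|)$, unless a non-exceptional curve lies in $\Supp x(\tau)$ for all $\tau$, in which case the cost of $x$ is $+\infty$. Dominated convergence concludes.
\end{proof}

A family of cost zero will be called \emph{critical}.

\subsection{Contractions}

Let $W$ be a connected negative definite set of curves on $Y$, and $\Gamma$ a reduced divisor with no component in $W$. Define $a_N\in\Q$, for $N\in W$, by requiring that $K_Y+\Gamma+\sum(1-a_N)N$ be orthogonal to $W$. On a smooth component $E$ of $\Gamma$, adjunction writes this divisor as $K_E+\sum_p(1-w_p)p$. We use the following standard facts; see \cite[Section~4.1]{KM98} and \cite[Sections~3.3 and~4.1]{Kol13}.

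\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} We have $w_p\le1$. If, after $W$ is contracted, a second branch of $\Gamma$ passes through the image of $p$, then $w_p\le0$.
\item\label{C2} Suppose that $\Gamma\cup W$ is snc, that $\Gamma$ meets $W$, and that all $a_N\ge0$. Then $W$ contracts to a quotient singularity, and $\Gamma$ meets $W$ at most twice. If it does so twice, then $a_N=0$ along the chain joining the two points. If it does so once, at $p$, and $w_p>0$, then all $a_N>0$.
\item\label{C3} If $(L-\sum d_EE)\cdot N=0$ for all $N\in W$, then each $d_N$ is an affine function of the coefficients of the curves adjacent to $W$. This function is defined over $\Q$ and has positive slopes.
\end{enumerate}

\section{Reduction to polygonal families}\label{sec:polygonal}

Let $\varphi\in\mathcal E^1$ with $\sup\varphi=0$. For a prime divisor $E$ over $X$ and $\tau<0$, put
\[
d^\varphi_E(\tau)=\sup_{s>0}\frac{\tau-\varphi(s\ord_E)}s .
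\]
This is bounded, convex and nondecreasing in $\tau$, and we extend it continuously to $0$. For $\varphi=\varphi_x$ it is the coefficient of $E$ in the pullback of $D(x(\tau))$.

\begin{proposition}\label{prop:polygonal}
If $\varphi$ is nonconstant and $\Fna(\varphi)=0$, there is a critical polygonal family with $d_E(0)\le d_E^\varphi(0)$ for all curves $E$ on its model. The model may be required to contain finitely many given divisors over $X$. If $\varphi$ and these divisors are invariant under a torus, the model and the family may be chosen invariant.
\end{proposition}

\begin{proof}
\emph{Step 1: a lower bound for $\Fna(\varphi)$.}
On a model $Y$, put $D_{Y,\tau}=\sum_{E\subset Y}d_E^\varphi(\tau)E$, a possibly infinite sum, and $P_{Y,\tau}=L-D_{Y,\tau}$. Let $\Gamma$ be an snc divisor on $Y$ containing the exceptional curves, and let $\Gamma_\tau$ be the sum of its components with $d^\varphi_E(\tau)>0$. Set
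\[
h_\Gamma(\tau)=\sum_{E\subset\Gamma_\tau}A(E)\,P_{Y,\tau}\cdot E-K_X\cdot D_{X,\tau}.
\]
For a potential in $\mathcal H$, the function $h_\Gamma$ is at most the integrand of Lemma~\ref{lem:formula}. This follows from the projection formula and the inequality
\[
A(E')\ge\sum_{E\subset\Gamma}A(E)\ord_{E'}(E),
\]
which holds for all $E'$ because $(Y,\Gamma)$ is log canonical.

Formula \eqref{eq:IJ} extends to $\varphi$, with $D_{X,\tau}$ on the right, by monotone convergence along a decreasing approximation. Now take $\varphi_j$ as in \ref{R3}, with $\sup\varphi_j=0$. Pointwise convergence and convexity in $s$ give $d_E^{\varphi_j}(\tau)\to d_E^\varphi(\tau)$ for all $E$ and $\tau<0$. Both sides of \eqref{eq:IJ} converge, so Scheff\'e's lemma gives
\[
\int\sum_{C\subset X}\bigl|d_C^{\varphi_j}-d_C^\varphi\bigr|\,(L\cdot C)\,d\tau\longrightarrow0 .
\]
Along a subsequence, the classes $P_{Y,\tau}$ of $\varphi_j$ therefore converge to that of $\varphi$, on every model and for almost every $\tau$. In particular $P_{Y,\tau}$ is nef, and as in \eqref{eq:Phi},
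\[
h_\Gamma=(K_Y+\Gamma_\tau)\cdot P_{Y,\tau}-K_X\cdot L .
\]
Fatou's lemma yields an integrable function $\bar h$ with $\int\bar h\le0$ and $h_\Gamma\le\bar h$ almost everywhere, for every $\Gamma$. It follows that $P_{Y,\tau}\cdot E$ is integrable for exceptional $E$. By negative definiteness, every $d_E^\varphi$ is integrable.

\smallskip
\emph{Step 2: finitely many curves suffice.}
Suppose that only finitely many curves of $X$ have $d_C^\varphi\not\equiv0$. Take $\Gamma$ containing them and at least one divisor with $d_E^\varphi\not\equiv0$. Then $D_{Y,\tau}$ is a family of cost at most $0$, so it is critical.

Suppose now that there are infinitely many. Let $\tau_1$ be the infimum of the times at which some $K_Y+\Gamma_\tau$ is pseudoeffective, with $\tau_1=0$ if there are none. Then $\bar h\ge0$ after $\tau_1$. Also $\bar h\ge0$ when $D_{X,\tau}=0$.

If $D_{X,\tau}$ is small and contains a curve $C$, take $\Gamma$ containing the total transform of $C$. Then
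\[
h_\Gamma\ge\operatorname{lct}(C)\,P_{X,\tau}\cdot C-K_X\cdot D_{X,\tau}>0,
\]
because $\operatorname{lct}(C)\,L\cdot C$ is bounded below by a positive constant. Since $\int\bar h\le0$, it follows that $D_{X,\tau}\ne0$ for some $\tau<\tau_1$. Discard the times after $\tau_1$; we still have $\int\bar h\le0$. If finitely many curves remain, we conclude as before.

Otherwise let $C_1,C_2,\dots$ be the remaining curves, where the classes of $C_1,\dots,C_r$ span those of all the others. By the choice of $\tau_1$, the complement of finitely many $C_i$ has no nonzero logarithmic $2$-form. For $i>r$, a numerical relation gives a closed logarithmic $1$-form $\eta_i$ with a pole along $C_i$ and no other poles outside $C_1,\dots,C_r$. Thus $\eta_i\wedge\eta_j=0$.

We now argue as in the Castelnuovo--de Franchis theorem. The function $u=\eta_{r+1}/\eta_{r+2}$ is nonconstant, and closedness shows that every $\eta_i$ is pulled back from the Stein factorization of $u$. So, on a suitable model, all but finitely many $C_i$ are smooth fibres of one fibration, of class $F$, transverse to an snc divisor $\Gamma$ which contains the other $C_i$.

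We have $(K_Y+\Gamma_\tau)\cdot F\le0$ for $\tau<\tau_1$, since otherwise $K_Y+\Gamma_\tau+nF$ would be big for large $n$. Deleting these fibres from $D_{Y,\tau}$ adds a nonnegative multiple of $F$ to $P_{Y,\tau}$. This preserves nefness and does not increase $h_\Gamma$. We may assume that $\Gamma$ contains some $C_i$, and we obtain a critical family.

If $\varphi$ is invariant under a torus, only invariant curves occur, because $L\cdot D_{X,\tau}$ is finite. All the blowups above can then be made at fixed points.

\smallskip
\emph{Step 3: making the family polygonal.}
Divide the time axis into finitely many intervals $I$ on whose interiors the support $\Delta'$ is constant. Suppose first that $I$ is bounded. Suppose that the components of $\Delta'$ are divided into three kinds: \emph{frozen} curves, with $d_E$ affine on $I$; \emph{null} curves, with $P_\tau\cdot E=0$ on $I$; and \emph{free} curves. Initially all are free, and we use induction on the number of free curves.

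The null curves are negative definite, since $P_\tau$ is big. For a free curve $G$, let $\widehat G\ge G$ be the divisor orthogonal to the null curves that is obtained by adding a combination of them to $G$. Put $\chi_G=-(K_Y+\Delta')\cdot\widehat G$.

If all $\chi_G\le0$, replace $D_\tau$ on $I$ by the affine interpolation of its end values. This is again a family. It differs from $D_\tau$ by a nonnegative combination of the $\widehat G$, so it is again critical.

Suppose that $\chi_G>0$ for some $G$. Let $l_1,l_2$ be the one-sided tangent lines of $d_G$ at the ends of $I$, omitting $l_2$ if it is vertical. Put $\psi=d_G-P_\tau\cdot G/|\widehat G^2|$ if $\widehat G^2<0$, and $\psi=-\infty$ otherwise. In the first case $\psi$ is a constant plus a nonnegative combination of the other non-null coefficients, so it is convex. Let
\[
u=d_G-\max\{l_1,l_2,\psi\}\ge0 .
\]
Then $L-D_\tau+u\widehat G$ is nef. By \ref{C3} the coefficients of $D_\tau-u\widehat G$ are convex on $I$. They have the old values and slopes at each end of $I$ other than $0$. So this is a path, of cost at most $-\chi_G\int u$, and Lemma~\ref{lem:nonneg} forces $u=0$. Hence $I$ splits into at most three intervals, on each of which $G$ is frozen or null. This completes the induction.

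Finally, suppose that $I$ is unbounded and $\Delta'\ne0$. Then $\Delta'$ is exceptional, since the cost is finite. Run the same induction with $l_1=0$, keeping only the unbounded subinterval, on which no curve is frozen. We reach a half-line on which $h=\sum\chi_Gd_G\le0$, contrary to \eqref{eq:small}. So $D_\tau=0$ for $\tau\ll0$. Step 3 has not changed $D_0$.
\end{proof}

\section{The equilibrium equations}\label{sec:equilibrium}

For a critical polygonal family, the function $H(\tau)=\int_{-\infty}^\tau h$ is nonnegative by Lemma~\ref{lem:nonneg}. By \eqref{eq:small} it is positive just after $D_\tau$ becomes nonzero. Stopping at its next zero and translating, we obtain a critical family with $h<0$ just before $0$. We call such a family \emph{tight}. If the original family is rational, so is the tight one, because the stopping time is a breakpoint or a double root of a rational quadratic. In this section $D_\tau$ is tight.

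\subsection{Pieces and fluxes}

\begin{lemma}\label{lem:types}
The dual graph of $\Delta$ is a forest, and one of the following holds.
\begin{enumerate}[label=\textup{(\Roman*)}]
\item $P_0$ is big.
\item $P_0\equiv mF$, where $m>0$, $F$ is the fibre of a ruling of $Y$, and $\Delta\cdot F\in\{1,2\}$.
\item $P_0\equiv0$.
\end{enumerate}
In case \textup{(III)}, and in case \textup{(II)} with $\Delta\cdot F=2$, we have $h(0)=0$.
\end{lemma}

\begin{proof}
Just before $0$ we have $(K_Y+\Delta)\cdot P_\tau<0$, so $H^0(K_Y+\Delta)=0$. By duality, $\operatorname{Pic}^0(Y)\to\operatorname{Pic}^0(\Delta)$ is surjective. Hence $\operatorname{Pic}^0(\Delta)$ is compact, and the dual graph has no cycle.

Suppose that $P_0^2=0$ and $P_0\not\equiv0$. Then $D_0\cdot P_0=L\cdot P_0>0$, so $h(0)\le0$ gives $K_Y\cdot P_0<0$. By the cone theorem, $P_0$ is orthogonal to an extremal ray. Contracting $(-1)$-curves orthogonal to $P_0$, we find a ruling with $P_0\cdot F=0$, and so $P_0\equiv mF$. The other assertions follow from $h(0)\le0$ and $K_X\cdot L\le0$.
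\end{proof}

A \emph{breakpoint} is $0$ or a time at which some $d_E$ is not affine. The open intervals between breakpoints are \emph{regular}. A component $E$ of $\Delta$ is \emph{absent} when $d_E=0$ and \emph{present} otherwise. It is \emph{born} at the last time at which it is absent. On a regular interval, a present curve is either \emph{active}, with $P_\tau\cdot E>0$, or \emph{null}, with $P_\tau\cdot E=0$. The null curves are negative definite. Each connected component of them meets an active curve: otherwise $D_\tau$ would have nonnegative intersection with all of its curves.

A \emph{stretch} of $E$ is a maximal closed interval on which $d_E$ is affine and nonconstant. On a stretch $P_\tau\cdot E$ is concave, so $E$ is either null throughout or active throughout the interior. In the second case we call the stretch a \emph{piece}. For a piece $Q$ we write $I_Q$ for the interval and $l_Q$ for the affine function, of slope $\lambda_Q>0$.

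A piece is \emph{abrupt} if $E$ is born at its left end $s$ and $m_Q:=P_s\cdot E>0$. For all other pieces we put $m_Q=0$. In case (II) with $\Delta\cdot F=1$, the last piece of the unique horizontal curve is the \emph{root}; it ends at $d_E(0)=L\cdot F$. In the other cases there is no root.

Let $x_E$ be the maximum of $0$ and the functions $l_Q$, for the pieces $Q$ of $E$. Then $D_\tau-x(\tau)$ is supported on curves orthogonal to $P_\tau$, so $D_\tau$ is the hull of $x(\tau)$.

On a regular interval define $B=\sum_{E\subset\Delta}(1-a_E)E$ as follows. We put $a_E=0$ for active curves and $a_E=1$ for absent curves, and we require $(K_Y+B)\cdot N=0$ for null curves $N$. For present $E$ put $\chi_E=-(K_Y+B)\cdot E$. With $e_E=2-2g(E)$, an active curve has
\begin{equation}\label{eq:chi}
\chi_E=e_E-\sum_{E'\sim E}(1-a_{E'}),
\end{equation}
where $\sim$ denotes adjacency in $\Delta$. We define the \emph{flux} of an oriented edge, and a function attached to each curve, by
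\[
y_{E,E'}(\tau)=\int_{-\infty}^\tau\bigl(a_{E'}\dot d_E-a_E\dot d_{E'}\bigr),\qquad
\Theta_E=L\cdot E+(e_E-\val E)\,d_E+\sum_{E'\sim E}y_{E,E'} .
\]
Here $\val E$ is the valence of $E$ in $\Delta$. These functions are continuous, and $y_{E,E'}=-y_{E',E}$.

While $E$ is absent, $y_{E,E'}=-d_{E'}$ and $\Theta_E=P_\tau\cdot E$. While $E$ is present, adjunction gives
\begin{equation}\label{eq:dTheta}
\dot\Theta_E=\chi_E\dot d_E ,
\end{equation}
which vanishes if $E$ is null.

Let $W$ be a connected set of components of $\Delta$, and let $\Gamma$ be a set of neighbours of $W$ which includes all the present ones. Write $y_{E,W}$ for the flux of the edge from $E\in\Gamma$ into $W$. Summing the definitions gives
\begin{equation}\label{eq:sum}
\sum_{N\in W}\Theta_N+\sum_{E\in\Gamma}y_{E,W}=L\cdot W-(K_Y+W+\Gamma)\cdot\sum_{N\in W}d_NN .
\end{equation}
In particular $h=\sum\Theta_E$, summed over the present curves.

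Suppose moreover that $W$ is negative definite and that $\Theta_N=P_\tau\cdot N=0$ on $W$. Let $w_E$ be the numbers $w_p$ of Section~\ref{sec:prelim} for the pair $(W,\Gamma)$. In \eqref{eq:sum} we may replace $K_Y+W+\Gamma$ by $\sum a_NN$, with the $a_N$ of that pair. This gives
\begin{equation}\label{eq:leg}
\sum_{E\in\Gamma}y_{E,W}\in\sum_{E\in\Gamma}w_Ed_E+\Q .
\end{equation}

\subsection{The first variation}

\begin{lemma}\label{lem:equilibrium}
\begin{enumerate}[label=\textup{(\roman*)}]
\item All $a_E$ are nonnegative.
\item $\Theta_E$ vanishes on null stretches. On a piece $Q$ it equals $m_Q$ at the left end, and it vanishes at the right end unless $Q$ is the root.
\item $\int_{I_Q}\Theta_E\,d\tau=0$ for every piece.
\item $\chi_E\ge0$ just before the right end of every piece other than the root, and just after the left end of every piece that is not abrupt.
\end{enumerate}
\end{lemma}

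\begin{proof}
Let $Q$ be a piece of $E$ with $I_Q=[s,t]$, and let $u$ be a convex piecewise affine function. If $Q$ is the root, assume that $u=0$ near $0$. Replace $l_Q$ by $l_Q+\eps u$, for small $\eps>0$, and call the resulting path $x^\eps$.

Consider a regular interval, and let $\delta$ be the distance from $\tau$ to its ends. The following quantities are at least a fixed positive multiple of $\delta$:
\begin{itemize}
\item $P_\tau\cdot E'$, for active $E'$;
\item $d_{E'}$, for present $E'$, and $d_{E'}-l_{Q'}$, for a piece $Q'$ of $E'$ not containing the interval;
\item $(P_\tau\cdot C)/(\Delta_\tau\cdot C)$, for a curve $C\not\subset\Delta_\tau$ meeting $\Delta_\tau$.
\end{itemize}
The last bound is uniform in $C$, because $P_\tau\cdot C$ is still nonnegative at the right end. So, for $\delta$ larger than a fixed multiple of $\eps$, the hull of $x^\eps$ is $D_\tau+\eps u\widehat E$ inside $I_Q$ and $D_\tau$ outside. Here $\widehat E$ is the correction of $E$ orthogonal to the null curves. Inside $I_Q$ the integrand thus changes by $\eps u\chi_E$.

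Near a breakpoint where $P_\tau$ is big, the positive part changes by $O(\eps)$ during a time $O(\eps)$. So does $\Phi$, with one exception. If $Q$ is abrupt, the birth of $E$ moves, and this contributes $\eps m_Qu(s)/\lambda_Q+O(\eps^2)$ to the cost.

It remains to treat the final time in cases (II) and (III). If there is no root, stop the path a large multiple of $\eps$ before $0$. Since $h(0)=0$, this changes the cost by $O(\eps^2)$. If there is a root, the perturbation near $0$ is vertical, and so are the null curves. Then $P(x^\eps)$ lies between the nef classes $P_\tau\pm O(\eps)F$ in the pseudoeffective order, and $\Phi$ again changes by $O(\eps)$.

Lemma~\ref{lem:nonneg} and \eqref{eq:dTheta} now give
\begin{equation}\label{eq:variation}
m_Qu(s)+\int_s^t\dot\Theta_E\,u\,d\tau\ge0 .
\end{equation}
At the birth of $E$ we have $\Theta_E=P_\tau\cdot E$. Taking $u=\pm1$ on successive pieces proves (ii). Taking $u=\pm\tau$ proves (iii) for all pieces but the root, and the root then satisfies (iii) because $\int h=0$. Taking $u=(\tau'-\tau)_+$ gives $\int_s^{\tau'}\Theta_E\ge0$ for all $\tau'\in(s,t)$, which implies (iv).

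For (i), consider a null stretch of a curve $N$. Since $P_\tau\cdot N=0$, the convex coefficients of the neighbours of $N$ have affine sum, so each is affine. Repeating this, we see that the null component of $N$, its active neighbours, and $a_N$ are constant along the stretch. Add the lower bound $l+\eps$ to $x_N$, where $l$ is the affine function equal to $d_N$ on the stretch. Let $\widehat N$ be the correction of $N$ orthogonal to the other null curves. As above, the integrand changes by
\[
-\eps(K_Y+\Delta_\tau)\cdot\widehat N=\eps\,a_N|\widehat N^2|
\]
along the stretch, and the other contributions are $O(\eps^2)$. Hence $a_N\ge0$.
\end{proof}

By (i), fact \ref{C2} applies to every null component. Let $E$ be active, let $E'\sim E$, and put $w=a_{E'}\in[0,1]$. We call the edge $(E,E')$ a \emph{bridge} if $E'$ is active or lies in a null component meeting a second active curve. Otherwise we call it a \emph{leg}. By \eqref{eq:leg}:
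\begin{itemize}
\item on a leg, $y_{E,E'}\in wd_E+\Q$;
\item on a bridge, $w=0$ and the flux is constant, and the sum of the fluxes at its two ends is rational.
\end{itemize}
The active curves, joined by the bridges, form a forest with one tree for each component of $\Delta_\tau$. By \eqref{eq:chi},
\begin{equation}\label{eq:two}
\text{an active curve with $\chi_E\ge0$ has at most two bridges, and $\chi_E=0$ if it has two.}
\end{equation}

\section{Rationality of the fluxes}\label{sec:galois}

A curve is \emph{continuing} at a breakpoint $\tau_*$ if $\tau_*$ is interior to one of its pieces. Starting from a critical polygonal family, consider all the tight ones on the same model with smaller or equal $D_0$. Choose one with the fewest pieces. Then
\begin{equation}\label{eq:minimal}
\begin{gathered}
\text{$\Delta$ is connected, and for every breakpoint $\tau_*<0$,}\\
\text{every connected component of $\Delta_{\tau_*}$ contains a continuing curve.}
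\end{gathered}
\end{equation}
Indeed, the restriction of a family to a component of $\Delta$ is a family, and the cost is additive. If a component of $\Delta_{\tau_*}$ had no continuing curve, the restriction to it, stopped at $\tau_*$, would be critical by Lemma~\ref{lem:equilibrium}(iii). It would have fewer pieces.

\begin{proposition}\label{prop:flux}
For a tight family satisfying \eqref{eq:minimal}, the flux of every bridge is rational.
\end{proposition}

The proof occupies the rest of this section.

\subsection{Conjugating the equations}

Let $\sigma$ be a field automorphism of $\C$. On a regular interval, write the flux of an edge leaving an active curve $E$ as $wd_E+r$, and put $z=\sigma(r)-r$. Thus $z=0$ on legs, and $z$ has opposite values at the two ends of a bridge. Let $Z_E$ be the sum of the $z$ over the edges leaving $E$. Then
\begin{equation}\label{eq:div}
\sum_{E\text{ active}}Z_E=0,\qquad\Theta_E=\chi_Ed_E+\rho\quad\text{with}\quad\sigma(\rho)-\rho=Z_E .
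\end{equation}

To a piece $Q$ of $E$ we attach \emph{kinks} $(\xi,\gamma,\zeta)$, where $\xi$ is the value of $d_E$ at the time in question:
\begin{itemize}
\item at each interior breakpoint, one for each edge, where $\gamma$ and $\zeta$ are the jumps of $w$ and $z$;
\item at the right end, unless $Q$ is the root, with $(\gamma,\zeta)=(-\chi_E,-Z_E)$;
\item at the left end, unless $Q$ is abrupt, with $(\gamma,\zeta)=(\chi_E,Z_E)$.
\end{itemize}
Continuity of the fluxes and Lemma~\ref{lem:equilibrium}(ii) give, for each kink,
\begin{equation}\label{eq:kink}
\zeta=-\gamma\,(\sigma(\xi)-\xi).
\end{equation}
In particular $\zeta=0$ when $\gamma=0$. With \eqref{eq:two}, this shows that a piece with two bridges at an end carrying a kink has $Z_E=0$ there. So $z$ passes unchanged through such a piece.

Regard $\Theta_E|_{I_Q}$ as a function of $d_E>0$, extended by zero. If $Q$ is not the root, this function is $\sum\gamma\,(\xi-d_E)_+$, and Lemma~\ref{lem:equilibrium}(iii) reads $\sum\gamma\xi^2=0$. Apply $\sigma$ and subtract. Using \eqref{eq:kink} and $\lambda_Q\int_{I_Q}Z_E\,d\tau=-\sum\xi\zeta$, we obtain
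\begin{equation}\label{eq:conj}
2\int_{I_Q}Z_E\,d\tau=-\sum_{\text{kinks of }Q,\ \gamma\ne0}\frac{\zeta^2}{\lambda_Q\gamma}.
\end{equation}
The same identity holds for the root. There one adds to the function its last affine part $\chi_Ed_E+\rho$, and uses that the final value $L\cdot F$ is rational.

\subsection{A tower of square roots}

Call a piece other than the root a \emph{tip} if it has exactly one bridge just before its right end. The flux of that bridge is the \emph{final flux} of the tip.

\begin{lemma}\label{lem:tower}
On every bridge, $z$ equals up to sign the value of $z$ on the last bridge of some tip. The final fluxes of all tips lie in a tower of real quadratic extensions of $\Q$.
\end{lemma}

\begin{proof}
Take a bridge on a regular interval ending at $\tau_*$. Prolong it in both directions through pieces that end at $\tau_*$, are not the root, and have two bridges. This preserves $z$ up to sign. If we reach a tip, we are done. Otherwise we reach two continuing curves. (This cannot happen at $\tau_*=0$, since there is at most one root.) The edges leaving these curves towards each other are still bridges after $\tau_*$, with the same fluxes. The first assertion follows by descending induction on time.

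The argument also shows the following. If an edge of a continuing curve turns from a bridge into a leg at $\tau_*$, then its $z$ is, up to sign, that of a tip ending at $\tau_*$.

Now order the tips by their right ends. Let $Q$ be a tip, with final flux $y$ and right end $t$. Let $k$ be a field containing the final fluxes of the tips that end before $t$, and let $\sigma$ fix $k$. Let $[t',t]\subset I_Q$ be the maximal interval on which the last bridge of $Q$ is a bridge. Every other bridge of $Q$ turns into a leg before $t$, so it has $z=0$.

Hence $Z_E$ equals $z=\sigma(y)-y$ on $(t',t)$ and $0$ on the rest of $I_Q$. At most two kinks have $\zeta\ne0$, and for these $\zeta=\pm z$. So \eqref{eq:conj} reads $2(t-t')z=cz^2$, with $c$ independent of $\sigma$. The orbit of $y$ under $\Aut(\C/k)$ therefore has at most two elements, and $[k(y):k]\le2$.
\end{proof}

\subsection{Definiteness}

\begin{lemma}\label{lem:definite}
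Suppose that all the numbers $z$ are real. Then, at each breakpoint $\tau_*$, the sum of $\zeta^2/(\lambda_Q\gamma)$ over the kinks with $\gamma\ne0$ is nonpositive. It is zero only if all $\zeta$ vanish.
\end{lemma}

\begin{proof}
At $\tau_*=0$, every kink has $\gamma\le0$ by Lemma~\ref{lem:equilibrium}(iv). Let $\tau_*<0$. Superscripts $\pm$ refer to the regular intervals after and before $\tau_*$.

A \emph{port} is a curve that is continuing, or is born abruptly, at $\tau_*$. The other curves of $\Delta^+$ form connected components $W$, on which $\Theta_N(\tau_*)=0$. An edge between two ports has $w^+=0$, so its kinks have $\gamma\le0$. Every other kink with $\gamma\ne0$ belongs to a curve of some $W$, or to an edge from a port into $W$. We treat each $W$ separately.

After $\tau_*$, the active curves of $W$ have $\chi^+\ge0$. By \eqref{eq:two} they form a chain of bridges, and the ports adjacent to $W$ lie at its ends. If there are two ports, then all these curves have $\chi^+=0$ and both ports have $w^+=0$, so all $\gamma\le0$. If there is no continuing port, then by \eqref{eq:minimal} all curves of $W$ are born at $\tau_*$. Every kink then has $\xi=0$, so $\zeta=0$.

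We are left with a single port $E$, which is continuing. By \eqref{eq:minimal} and \eqref{eq:two}, on each side of $\tau_*$ the active curves of $W$ form a chain of bridges starting from $E$. Put $y=y_{E,W}(\tau_*)$ and $z=\sigma(y)-y$. Let $\kappa^\pm$ be the one-sided derivatives of
\[
y_{E,W}+\sum_{N\in W\text{ present}}\Theta_N .
\]
If the chain on a given side is nonempty, then $\kappa^\pm$ is $\lambda\chi$ for its last curve. Otherwise $\kappa^\pm$ is $\lambda w$ for the edge from $E$.

If both chains are empty, or if $z=0$, then all $\zeta$ vanish. Otherwise exactly two kinks have $\zeta\ne0$. They have $\zeta=\pm z$, and $\lambda\gamma$ equal to $\kappa^+$ and $-\kappa^-$. So $\kappa^\pm>0$, and the contribution of $W$ is $z^2(1/\kappa^+-1/\kappa^-)$. It remains to prove that $z\ne0$ implies $\kappa^+>\kappa^-$.

Let $E_*$ be the last curve with $P_{\tau_*}\cdot E_*>0$ in the chain after $\tau_*$, counting $E$ as its first curve. If $E_*=E$, put $W'=W$. Otherwise let $W'$ consist of $E_*$ and the curves of $W$ that it separates from $E$; in this case $E_*$ lies on both chains. Let $E_1$ be the unique neighbour of $W'$ in $\Delta^+$. Then $a^\pm_{E_1}=0$, and $y_{E_1,W'}(\tau_*)$ is moved by $\sigma$ by the same amount $z$. Moreover $\kappa^\pm$ are also the derivatives of $y_{E_1,W'}+\sum\Theta_N$, summed over the present curves of $W'$. All curves of $W'$ other than $E_*$ are orthogonal to $P_{\tau_*}$.

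Suppose that some curve of $W'$ is born at $\tau_*$. Its coefficient is then zero, so \ref{C3} shows that $d_{E_*}(\tau_*)$ is rational, and then that $d_N(\tau_*)$ is rational for all $N\in W'$. By \eqref{eq:sum} the flux into $W'$ is rational, contradicting $z\ne0$.

So $W'\subset\Delta^-$. Let $j_N\ge0$ be the jump of $\dot d_N$ at $\tau_*$. By \eqref{eq:sum},
\[
\kappa^+-\kappa^-=-\sum_{N\in W'}j_N\,(K_Y+\Delta^-)\cdot N
=\sum_{N\in W'}j_N\chi_N^-+\sum_{N\in W'}a_N^-\,\frac{d^+}{d\tau}(P_\tau\cdot N).
\]
For the second equality, write $\Delta^-=B^-+\sum_{N\subset\Delta^-}a_N^-N$. A curve with $a_N^->0$ is null before $\tau_*$, and the coefficient of each of its neighbours outside $W'$ is affine near $\tau_*$.

Every term on the right is nonnegative. If the chain before $\tau_*$ is nonempty, its last curve has $\chi^->0$, and has $j>0$ because its piece ends. If that chain is empty, then $w^->0$, so all $a_N^->0$ by \ref{C2}, and some curve of $W$ becomes active. In both cases $\kappa^+>\kappa^-$.
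\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flux}]
Choose a shortest tower $\Q=k_0\subset\dots\subset k_n\subset\R$ of quadratic extensions containing the final fluxes of the tips. Suppose that $n>0$. Extend the nontrivial automorphism of $k_n/k_{n-1}$ to an automorphism $\sigma$ of $\C$. By Lemma~\ref{lem:tower} all $z$ are real, and by the minimality of $n$ some tip has $z\ne0$. The kink at the right end of that tip has $\zeta\neq0$.

Sum \eqref{eq:conj} over all pieces. The left side is zero by \eqref{eq:div}. The right side is positive by Lemma~\ref{lem:definite}. This contradiction shows that $n=0$. By Lemma~\ref{lem:tower}, every automorphism of $\C$ then fixes the flux of every bridge.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{A rational critical family}

We keep the family of Proposition~\ref{prop:flux}. For a piece $Q$ of $E$, let $\Theta_Q$ be $\Theta_E|_{I_Q}$ regarded as a function of $d_E$, extended by zero. Then $\int\Theta_Q=0$.

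Call $d_E(\tau_*)$ the \emph{position} of $E$ at the breakpoint $\tau_*$. All fluxes leaving active curves now have the form $wd_E+r$ with $w,r\in\Q$. Hence every kink with $\gamma\neq0$ has rational position, and $\Theta_Q$ is affine near each irrational position. Irrational positions may still occur. We show that they can be moved without increasing the cost.

Fix a breakpoint $\tau_*$, and let $\Delta^+$ be the support just after $\tau_*$, with $\Delta^+=\Delta$ if $\tau_*=0$. A curve of $\Delta^+$ is \emph{open} if $P_{\tau_*}\cdot E>0$. The other curves form connected components, called \emph{blocks}. A block is \emph{rational} if all its curves and all its open neighbours have rational positions.

\begin{lemma}\label{lem:blocks}
A block $W$ that is not rational is of one of the following kinds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item It has one open neighbour, and this neighbour and all curves of $W$ have irrational positions.
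\item It has two open neighbours. The chain joining them, including its ends, has positive positions, and it contains every curve of $W$ with a piece meeting $\tau_*$.
\item It is a whole fibre in case \textup{(II)} with $\tau_*=0$, and all its curves have irrational positions.
\end{enumerate}
In case \textup{(II)}, the horizontal curves have rational positions at $0$. The neighbours of a curve born abruptly at $\tau_*$ have rational positions.
\end{lemma}

\begin{proof}
Suppose first that $P_{\tau_*}$ is big. By \eqref{eq:two}, the active curves of $W$ and its open neighbours form a chain of bridges after $\tau_*$ (before $\tau_*$ if $\tau_*=0$). So there are at most two open neighbours. If there are none, all positions vanish. If there is one, \ref{C3} shows that $W$ is rational or of kind (a).

Suppose that there are two, joined by the chain $N_0,\dots,N_k$. Suppose that some curve of the chain is born at $\tau_*$, and let $N_i$ be the first. We claim that $N_0$ has rational position. This is clear if $i=0$. If $i\geq1$, then
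\[
y_{N_{i-1},N_i}(\tau_*)=d_{N_{i-1}}(\tau_*),
\]
and we check that this flux is rational. For $i=1$ it is the flux of a bridge. For $i\ge2$, apply \eqref{eq:leg} to the component of $W\setminus N_i$ containing $N_1$, with $\Gamma=\{N_0,N_i\}$. Both numbers $w$ vanish, because $K_Y+B^+$ is orthogonal to $W$ and $a^+=0$ along the chain. So the flux differs from that of a bridge by a rational number. The claim now follows from \ref{C3}.

By symmetry $N_k$ also has rational position, so $W$ is rational. If no curve of the chain is born at $\tau_*$, then \eqref{eq:two} on both sides of $\tau_*$ gives the description in (b). The same arguments prove the assertion about abrupt births.

Now let $\tau_*=0$, in case (II) or (III). Suppose that there is no root. The active curves just before $0$ form a chain $E_1,\dots,E_k$ of bridges. Since $h<0$ there, one of them has $\chi>0$. It is an end of the chain, say $E_1$, and it has rational position.

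In case (III), apply a $\Q$-linear map $\R\to\Q$ killing $1$ to the coefficients of $D_0\equiv L$. We obtain a divisor $R\equiv0$ in which $E_1$ has coefficient zero. By \ref{C3}, the equations $R\cdot E_i=0$ show successively that all coefficients of $R$ vanish. So all positions are rational.

In case (II), the equation $D_0\cdot F=L\cdot F$ gives the rationality of a unique horizontal curve, with or without a root. If there are two sections, it suffices to treat one of them, and we may assume that $E_1$ is vertical. Being an end of the chain, $E_1$ lies in a block that meets only one section. This block is not a whole fibre, so \ref{C3} applies to it. Finally, by \ref{C3} every block that is not a whole fibre is rational. The positions on a whole fibre are rational up to adding a real multiple of the fibre.
\end{proof}

\begin{proposition}\label{prop:rational}
There are rational critical polygonal families whose final divisors are arbitrarily close to $D_0$, after pullback to a higher model. They may be chosen invariant under a torus preserving $Y$ and $\Delta$.
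\end{proposition}

\begin{proof}
Introduce unknowns $c_Q,\beta_Q$ for each piece, and $t_*$ for each breakpoint $\tau_*$. Impose the equation
\[
c_Q+\beta_Q\xi=t_*\qquad\text{whenever $\tau_*\in I_Q$ and the position $\xi=l_Q(\tau_*)$ is rational.}
\]
This linear system is defined over $\Q$, and the given family solves it. Choose a rational solution very close to that one. Put $\tilde l_Q(\tau)=(\tau-c_Q)/\beta_Q$, and form the path $\tilde x$ from these functions, ending at the time $t_0$ that corresponds to $0$. We claim that, for almost all $\tau<t_0$,
\begin{equation}\label{eq:upper}
\Phi(\tilde x(\tau))\le\sum_Q\Theta_Q\bigl(\tilde l_Q(\tau)\bigr).
\end{equation}

The right side has integral $\sum\beta_Q\int\Theta_Q=0$. Indeed, a piece ending at $0$ either reaches its old final position at $t_0$, or has $\Theta_Q=0$ near that position. So \eqref{eq:upper} and Lemma~\ref{lem:nonneg} show that $\tilde x$ has cost zero. Its hull, pulled back to a log resolution, is the required family. Any new curves in the hull are negative curves, hence torus invariant.

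To prove the claim, fix a small $\delta>0$, and take the perturbation much smaller than $\delta$. At distance at least $\delta$ from the breakpoints, the two sides of \eqref{eq:upper} are the same affine function of the active coefficients, as in the proof of Lemma~\ref{lem:equilibrium}.

Now let $|\tau-\tau_*|<\delta$. Only the pieces meeting $\tau_*$ affect the hull. We pass from $\tilde x(\tau_*-\delta)$, where equality holds, to $\tilde x(\tau)$ in two moves. First we raise the values of the pieces with rational position, following the functions $\tilde l_Q$. Then we raise the values of the pieces with irrational position.

During these moves $L-x$ is big, and the negative part consists of curves orthogonal to $P_{\tau_*}$. This is clear if $P_{\tau_*}$ is big. At the final time in case (II), it holds because the horizontal coefficients stay below their final values and $P(x)$ is close to $mF$. In case (III) there is only the first move, which we describe below.

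Away from finitely many instants, the derivative of $\Phi$ along a move is $\sum\tilde\chi_E\dot x_E$, summed over the curves that are currently active. Here
\[
\tilde\chi_E=e_E-\sum_{p\in E}(1-\tilde w_p),
\]
and the $\tilde w_p$ are computed by contracting the current null curves, with the active curves as boundary.

A piece can fail to be active only near one of its ends. There $\Theta'_Q\ge0$ by Lemma~\ref{lem:equilibrium}(iv), since the root stays active and an abrupt piece is active exactly after $t_*$. So it suffices to prove two things: that $\tilde\chi_E\le\Theta_Q'$ for each moving active piece, and that the jumps of the two sides agree.

\smallskip
\emph{The first move.} The divisor $x$ stays below $D_{\tau_*+2\delta}$, or below $D_0$ if $\tau_*=0$. So its hull is supported on $\Delta^+$. On open curves the hull equals $x$. On a block it depends only on the values of $x$ on the block and on its open neighbours.

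On a rational block, all these values pass through their old positions at the common time $t_*$, with slightly changed slopes. Being active, null or absent on one side of $t_*$ is decided by strict inequalities between these slopes. So the pattern on each side, and hence each $w$ and $\chi$, is the same as in the original family. In case (III) this shows that $P(x)=(t_0-\tau)R$, where $R$ is effective with support $\Delta$ and is nef. In particular $P(x)$ is big.

In kind (a) of Lemma~\ref{lem:blocks} nothing moves. In kinds (b) and (c), the edge from an open neighbour into the block leads to another active curve, both originally and now. So $\tilde w\le0=w$ by \ref{C1}. In kind (b), a moving active curve inside the block has two such edges, so $\tilde\chi_E\le0\le\Theta'_Q$.

The only jumps come from abrupt births at $t_*$. They equal $m_Q$ on both sides of \eqref{eq:upper}, because the neighbours are then at their old, rational, positions.

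\smallskip
\emph{The second move.} Here $\Supp x$ is constant, so there are no jumps. Let $Q$ be an active piece of $E$ with irrational position $\xi$. For $p\in E$, let $w_p\ge0$ be the original value of $w$ along $Q$ near $\tau_*$, with $w_p=1$ if $p$ is not a node of $\Delta$. We show that $\tilde w_p\le w_p$, which gives $\tilde\chi_E\le\Theta'_Q$.

By \ref{C1}, we may assume that $p$ is a node of $\Delta$, and that no second active branch passes through its image. Let $W$ be the current null component at $p$, which may be empty. Its curves are orthogonal to $P_{\tau_*}$, and all its neighbours other than $E$ have coefficient zero in $D_{\tau_*}$. By \ref{C3} its curves have irrational, hence nonzero, coefficients in $D_{\tau_*}$. So $W\subset\Delta$.

By \eqref{eq:leg}, the original flux of the edge at $p$, at time $\tau_*$, lies in $\tilde w_p\xi+\Q$. It also lies in $w_p\xi+\Q$. Since $\xi$ is irrational, $\tilde w_p=w_p$. This proves \eqref{eq:upper}.
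\end{proof}

\subsection{Construction of the test configuration}

\begin{lemma}\label{lem:algebraic}
A rational tight family defines a nontrivial normal ample test configuration with $\Fna=0$.
\end{lemma}

\begin{proof}
We show that $P_{\tau_*}$ is semiample at every breakpoint. Suppose first that $P_{\tau_*}$ is big. By Artin's criterion \cite{Art62}, it suffices to show that each connected component $W$ of its null locus contracts to a rational singularity. This is clear if $W$ is exceptional over $X$. Otherwise $W$ meets a present curve of positive degree against $P_{\tau_*}$. Let $\Gamma$ be the sum of the open curves. By \ref{C2}, it suffices to show that the numbers $a_N$ of $(W,\Gamma)$ are nonnegative on a log resolution.

If $\tau_*<0$, then $W$ is a block. By Lemma~\ref{lem:equilibrium}, the divisor $-(K_Y+B^+)$ is nef on $W$, and $a^+\ge0$. The negativity lemma gives $a_N\ge a_N^+\ge0$.

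If $\tau_*=0$, blow up so that the union of $\Delta$ and the null locus is snc. For $N\in W$, let $\widehat N$ be its correction orthogonal to the other curves of $W$. We have $h(0)=0$ by Lemma~\ref{lem:equilibrium}(ii). For small $t>0$,
\[
P(D_0+tN)=P_0-t\widehat N,\qquad\Phi(D_0+tN)=t\,a_N|\widehat N^2|.
\]
Replace $d_N$ by $\max\{d_N,\ d_N(0)+\kappa(\tau+\eps)\}$, with $\kappa$ large. As $\eps\to0$, the cost changes by
\[
\tfrac12\kappa\,a_N|\widehat N^2|\,\eps^2+O(\eps^2),
\]
where the implied constant does not depend on $\kappa$. Lemma~\ref{lem:nonneg} gives $a_N\ge0$.

In case (II), $P_0$ is the pullback of a $\Q$-divisor of positive degree on the base of the ruling, so it is semiample. In case (III), $\Delta$ supports a nef and big divisor, so it is connected. Its active curves just before $0$ have $\chi\ge0$, and one has $\chi>0$. By \eqref{eq:chi} and \ref{C2}, all its components are rational. The Albanese map then contracts a big divisor, so it is constant. Hence $P_0$ is $\Q$-linearly trivial.

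On the cone over each regular interval, the Rees algebra of \eqref{eq:filtration}, with $x=D$, is a multisection ring of two semiample $\Q$-divisors. So the Rees algebra is finitely generated. It is normal because it is defined by valuations. It therefore gives a normal ample test configuration, with the nonconstant potential $\varphi_D$. Lemma~\ref{lem:formula} gives $\Fna=0$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:A} and \ref{thm:B}}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Necessity follows from \ref{R2}. Conversely, suppose that $\Fna>0$ on nontrivial test configurations, so that \eqref{eq:S} holds. If there is no PSC metric, \ref{R2} gives a nonconstant $\varphi$ with $\Fna(\varphi)=0$. Propositions~\ref{prop:polygonal}, \ref{prop:flux} and~\ref{prop:rational} give a rational critical polygonal family, which we make tight. This contradicts Lemma~\ref{lem:algebraic}.
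\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Necessity is proved in \cite{BDL20}. Suppose that $(X,L)$ is K-polystable and that $c_1(L)$ has no scalar-flat metric. Then \eqref{eq:S} holds by \ref{R5}, and the Futaki character vanishes on a maximal compact torus $T$. By \ref{R1} there is a $T$-invariant $\varphi$ with $M^{\NA}(\varphi)=0$ that is not a real product.

As in the previous proof, we obtain a nontrivial $T$-equivariant test configuration with $M^{\NA}=0$. By \ref{R5}, a base change of it has zero Donaldson--Futaki invariant, so it is a product. This is a contradiction if $T$ is trivial. A toric surface has $K_X\cdot L<0$, so it remains to treat $T=S^1$. In this case we first normalize $\varphi$.

Choose the linearization so that the weights on $H^0(X,kL)$ range from $0$ to $kb$. There are prime divisors $E_\pm$ over $X$ such that a section of weight $j$ vanishes to order $j$ along $E_+$ and $kb-j$ along $E_-$. Let $\bar b\in(0,b)$ be the barycentre of the Duistermaat--Heckman measure.

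For $s\in\R$, let $\varphi_s$ be the twist of $\varphi$ which shifts the filtration by $-sj$ in weight $j$; see \cite{Li22,BJ25}. Twisting preserves $M^{\NA}$, since the Futaki character vanishes. The function $s\mapsto J^{\NA}(\varphi_s)$ is convex and proper, so we may assume that it is minimal at $s=0$. We also assume $\sup\varphi=0$. For $s\ge0$ we have
\[
\sup\varphi_s=\varphi(s\ord_{E_+}),\qquad E^{\NA}(\varphi_s)=E^{\NA}(\varphi)-s\bar b .
\]
These identities are immediate for test configurations and pass to decreasing limits. The right derivative of $\varphi(s\ord_{E_+})$ at $0$ is $-d^\varphi_{E_+}(0)$. Minimality thus gives $d^\varphi_{E_+}(0)\le\bar b$, and symmetrically $d^\varphi_{E_-}(0)\le b-\bar b$.

Now carry out the construction on a model containing $E_\pm$. Each step lowers the final divisor or changes it arbitrarily little. So the resulting tight family has $d_{E_\pm}(0)<b$. If its test configuration is a product after base change, the generating subgroup commutes with $T$, and so lies in $T_\C$. But a nontrivial product configuration of $T_\C$ has $d_{E_+}(0)=b$ or $d_{E_-}(0)=b$. This contradiction completes the proof.
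\end{proof}

\subsection{Proof of Corollary \ref{cor:C}}

If the metric exists, then $\Fna>0$ on nonconstant potentials by \ref{R1} or \ref{R2}. Lemma~\ref{lem:formula}, which does not use \eqref{eq:S}, gives \eqref{eq:criterion}.

Conversely, suppose that a nontrivial test configuration has $\Fna\le0$. On a log resolution of the base ideals of its filtration, it gives a rational polygonal family of nonpositive cost. If the function $H$ of Section~\ref{sec:equilibrium} takes a negative value, stop at a rational time where $H$ and $h$ are both negative. Otherwise stop at the first return of $H$ to zero. In both cases $h<0$ just before the end, so the dual graph of $\Delta$ is a forest, as in Lemma~\ref{lem:types}. The restriction to one of its trees violates \eqref{eq:criterion}.

Thus \eqref{eq:criterion} implies that $\Fna>0$ on all nontrivial test configurations. When $K_X\cdot L=0$, the Donaldson--Futaki invariant is at least $M^{\NA}=\Fna$ \cite{BHJ2017}, so $(X,L)$ is K-polystable. Theorems~\ref{thm:A} and~\ref{thm:B} now give the metric. \qed

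\end{document}
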